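\documentclass[a4paper,10pt]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\e}{\varepsilon}
\newcommand{\M}{\mathcal{M}}
\newcommand{\les}{\preccurlyeq}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\Hess}{Hess}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}
\title{On quantitative compactness\\ for manifolds with Ricci curvature bounded below}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
By Gromov's theorem, the closed Riemannian $n$-manifolds with a given lower bound on the Ricci curvature and a given upper bound on the diameter form a totally bounded set for the Gromov--Hausdorff distance. We determine the growth exponent of the Kolmogorov $\e$-entropy of this set in the noncollapsed case. For $n\ge4$ the entropy is $\e^{-(n-2)+o(1)}$, whereas Gromov's argument gives the bound $\e^{-2n+o(1)}$. The exponent $n-2$ is already attained by metrics on a torus that are uniformly close to a flat one. When no lower bound on the volume is imposed, we show that the exponent lies between $n-2$ and $n-1$.
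\end{abstract}

\section{Introduction}

Consider, for $D,v>0$, the classes of closed connected Riemannian manifolds of dimension $n$
\[
\M_{[D]}\doteq\big\{M\ \big|\ \Ric\ge-(n-1),\ \diam M\le D\big\},\qquad
\M_{[D,v]}\doteq\big\{M\in\M_{[D]}\ \big|\ \vol M\ge v\big\},
\]
endowed with the Gromov--Hausdorff distance $d_{GH}$. Gromov \cite{Gr} proved that they are totally bounded. This fact underlies the structure theory of Ricci limit spaces \cite{CC,CJN,CoN}, but it leaves open how many different shapes these classes contain at a given resolution. The usual measure of this number is the \emph{$\e$-entropy} $H_\e(\mathcal K)$ of a totally bounded set $\mathcal K$, that is, the base $2$ logarithm of the least number of sets of diameter at most $2\e$ that cover $\mathcal K$ (see \cite{KT}). It counts the bits needed to describe an element of $\mathcal K$ with accuracy $\e$.

Gromov's proof describes a manifold by an $\e$-net, which has $O(\e^{-n})$ points, and by the rounded distances between these points. It gives
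\begin{equation}\label{gromov}
H_\e(\M_{[D]})\le C\e^{-2n}|\ln\e|.
\end{equation}
We know of no published estimate that improves this exponent, even for $\M_{[D,v]}$. (The combinatorial types of coverings by small balls, a different enumeration problem, are studied in \cite{BBCM}.) The order of the entropy is known for other classes whose compactness comes from a one-sided differential inequality, such as convex functions \cite{Br} and K\"ahler potentials \cite{Hi}. Those are classes of functions on a fixed domain, compared in a norm. Here distances depend nonlinearly and nonlocally on the metric tensor, and a noncollapsed class may contain infinitely many homotopy types \cite{Pe}. The closest quantitative results are those of Cheeger and Naber \cite{ChN} and of Cheeger, Jiang and Naber \cite{CJN}, who bound the size of the region where a noncollapsed manifold is far from Euclidean. They do not bound the information carried by the remaining region, where small errors add up along geodesics.

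Our main result identifies the exponent for $\M_{[D,v]}$.

\begin{theorem}\label{main}
Let $n\ge4$, $D>0$ and $0<v<(D/\sqrt n)^n$. For all small $\e>0$ the following hold.
\begin{enumerate}
\item[(i)] There is $c=c(n,D)>0$ such that
\[
H_\e(\M_{[D,v]})\ge \frac{c}{|\ln\e|^{6(n-2)}}\cdot\frac1{\e^{\,n-2}}.
\]
\item[(ii)] For every $\alpha>0$ there is $C=C(n,D,v,\alpha)$ such that
\[
H_\e(\M_{[D,v]})\le \frac{C}{\e^{\,n-2+\alpha}}.
\]
\end{enumerate}
In particular, $\ln H_\e(\M_{[D,v]})/|\ln\e|\to n-2$ as $\e\to0$.
\end{theorem}

\begin{remark}
The restriction on $v$ only ensures that the class contains a flat torus with some room to spare, and (ii) holds for every $v>0$. Since a set and its closure have the same entropy, the theorem also applies to noncollapsed Ricci limit spaces. By (ii), all the distances in such a space can be stored with far fewer bits than there are points in an $\e$-net.
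\end{remark}

For the lower bound we create large positive Ricci curvature on a thin tube of codimension two in an almost flat torus. This leaves room for many independent perturbations. The upper bound is the main part of the work, and is obtained in three steps.
\begin{itemize}
\item[1.] Distances of size $\ell$ are recovered, up to about $\e$, from shorter distances and from data at the coarser resolution $w=\sqrt{\e\ell}$. On each cell of size about $w$ we store a few numbers describing a finite dimensional space of functions. If two manifolds have the same data, a smoothed distance function on the first can be copied to the second. The heat flow then turns the copy into a function with Lipschitz constant about $1+\e/\ell$.
\item[2.] On an almost Euclidean ball, the inverse metric tensor in harmonic coordinates has Laplacian bounded in $L^1$. It is therefore affine, up to an error $\e/\ell$, on all but about $w^{2-n}\ell/\e\le\e^{2-n}$ cells. Only the exceptional cells need individual data.
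\item[3.] A Whitney decomposition around the singular region combines the two descriptions.
\end{itemize}

The first step does not use the volume bound, and the same proof improves \eqref{gromov} on the whole of Gromov's class.

\begin{theorem}\label{general}
Let $n\ge4$ and $D,\alpha>0$. There are $c,C>0$ such that, for all small $\e>0$,
\[
\frac{c}{|\ln\e|^{6(n-2)}}\cdot\frac1{\e^{\,n-2}}\le H_\e(\M_{[D]})\le\frac{C}{\e^{\,n-1+\alpha}}.
\]
\end{theorem}

We do not close the gap in Theorem \ref{general}, nor do we determine the exponent for $n=2,3$. The assumption $n\ge4$ enters through the inequality $n/2\le n-2$.

Section \ref{sec:prel} collects estimates on the heat flow and on harmonic coordinates. The lower bounds are proved in Section \ref{sec:lower}, which is independent of the rest, and the upper bounds in Section \ref{sec:upper}.

\section{Heat flow and harmonic charts}\label{sec:prel}

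In this section and in Section \ref{sec:upper}, manifolds are closed and connected, of dimension $n\ge4$, with $\Ric\ge-(n-1)$. A diameter bound is imposed only in Subsections \ref{sub:sing} and \ref{sub:end}. For the upper bounds we may enlarge $D$, so we take $D\ge200$. We write $d_p=d(p,\cdot)$ and $V(x,r)=\vol B(x,r)$. The Euclidean ball of radius $r$ about the origin is $B^n_r$, and $[\varphi]_Q$ is the mean of $\varphi$ on $Q$.

We fix $\sigma>0$, small in terms of $n$, and set
\[
\Lambda\doteq\e^{-\sigma}.
\]
The constants $C$, and the required smallness of $\e$, depend on $n,D,\sigma$, and on $v$ when the class $\M_{[D,v]}$ is considered. We write
\[
X\les Y\quad\text{if}\quad X\le C\Lambda^cY\ \text{ with an exponent $c$ depending only on $n$.}
\]
Thus $|\ln\e|\les1$. A quantity is \emph{negligible} if it is $O(\e^N)$ for every $N$, uniformly in the manifold.

\subsection{The heat flow}

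Let $P_t=e^{t\Delta}$, with kernel $K_t$. For $0<t\le1$ and $d=d(x,y)$ one has
\begin{gather}
\frac{e^{-Cd^2/t}}{C\,V(x,\sqrt t)}\le K_t(x,y)\le\frac{Ce^{-d^2/(Ct)}}{V(x,\sqrt t)},\qquad
|\nabla_y\ln K_t(x,y)|\le\frac C{\sqrt t}\Big(1+\frac d{\sqrt t}\Big),\label{LY}\\
|\nabla P_t\varphi|^2\le e^{2(n-1)t}P_t|\nabla\varphi|^2.\label{BE}
\end{gather}
The Gaussian bounds are due to Li and Yau \cite{LY}. The gradient bound follows from them and from Hamilton's inequality \cite{Ha}, and \eqref{BE} is the Bakry--\'Emery estimate \cite{BE}. From \eqref{LY} and the Bishop--Gromov inequality we get, for $r=1,\infty$ and $R>0$,
\begin{equation}\label{tail}
\|\nabla P_t\varphi\|_{L^r}\le\frac C{\sqrt t}\|\varphi\|_{L^r},\qquad
\int_{M\setminus B(x,R)}\big(K_t+\sqrt t\,|\nabla_xK_t|\big)(x,y)\,dy\le Ce^{-R^2/(Ct)}.
\end{equation}
Laplacian comparison gives $\Delta d_p^2\le C(1+d_p^2)$ in the sense of distributions. By the inequalities of Gronwall and Jensen,
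\begin{equation}\label{lap}
P_td_p(x)\le\big(d(p,x)^2+Ct\big)^{1/2}\qquad\text{if }d(p,x)\le2D.
\end{equation}

\begin{lemma}\label{spaces}
Let $\e^2\le t\le D\e$, $w=\sqrt t$ and $x\in M$. There is a space $\mathcal F_x\subset C^\infty(M)$, of dimension at most $C|\ln\e|^{2n}$, with the following property. For every $f$ with $|f|\le D$ there is $h\in\mathcal F_x$ such that $P_tf-h$ and its gradient are negligible on $B(x,w)$.
\end{lemma}

\begin{proof}
Put $L=|\ln\e|$ and $\Omega=B(x,3Lw)$. Let $P^\Omega_s$ be the Dirichlet heat semigroup of $\Omega$, and $\Pi$ the spectral projection on the eigenvalues at most $L^2/t$. Then
\[
\operatorname{rank}\Pi\le e\operatorname{tr}P^\Omega_{t/L^2}\le e\int_\Omega K_{t/L^2}(y,y)\,dy\le CL^{2n}.
\]
Extend functions on $\Omega$ by zero, let $\mathcal F_x$ be the range of $P_{t/2}\Pi$, and take $h=P_{t/2}\Pi P^\Omega_{t/2}f$. We have $P_tf-h=P_{t/2}(f_1+f_2)$, where
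\[
f_1=P_{t/2}f-P^\Omega_{t/2}f,\qquad f_2=(1-\Pi)P^\Omega_{t/2}f.
\]
By \eqref{tail} and the strong Markov property, Brownian motion started in $B(x,2Lw)$ leaves $\Omega$ before time $t$ with probability at most $Ce^{-L^2/C}$. Hence $f_1$ is bounded on $M$ and negligible on $B(x,2Lw)$. Moreover $\|f_2\|_{L^1}\le De^{-L^2/2}\vol\Omega$. The conclusion follows from \eqref{LY} and \eqref{tail}.
\end{proof}

\subsection{Harmonic charts}

We say that $o\in M$ is \emph{$\delta$-regular} if $\Ric\ge-\delta$ and $d_{GH}(B(x,s),B^n_s)\le\delta s$ whenever $d(o,x)+s<1/\delta$. For small $\delta$, volume convergence \cite{Co} gives $C^{-1}s^n\le V(x,s)\le Cs^n$ for the balls contained in $B(o,100)$. Set $\beta\doteq\sigma/20$.

\begin{lemma}\label{chart}
There is $\delta=\delta(n,\sigma)\in(0,1/n)$ such that every $\delta$-regular point $o$ admits a harmonic map $u:B(o,100)\to\R^n$, with $u(o)=0$, having the following properties.
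\begin{enumerate}
\item[(i)] $0.9\,d(x,y)^{1+\beta}\le|u(x)-u(y)|\le1.1\,d(x,y)$ for all $x,y\in B(o,100)$.
\item[(ii)] If $x\in B(o,50)$, $0<s\le1$, and $\varphi$ is smooth near $\overline B(x,1)$, there is an affine function $a$ with
\[
\big[|\varphi-a\circ u|\big]_{B(x,s)}\le Cs^{2-\beta}\Big(\sup_{B(x,1)}|\varphi|+\sup_{r\le1}\big[|\Delta\varphi|\big]_{B(x,r)}\Big).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
{\bf 1.} We use the transformation theorem and the canonical Reifenberg theorem \cite[Theorems 7.2 and 7.10]{CJN}. Given $\beta'>0$, for small $\delta$ they provide a harmonic map $u$ on $B(o,100)$ with
\[
(1-\beta')\,d(x,y)^{1+\beta'}\le|u(x)-u(y)|\le(1+\beta')\,d(x,y).
\]
Moreover, for $x\in B(o,50)$ and $s\le1$, some invertible matrix $T$ makes $T(u-u(x))$ a $\beta's$-Gromov--Hausdorff approximation between $B(x,s)$ and $B^n_s$. For small $\beta'$ this gives (i).

\smallskip\noindent{\bf 2.} We claim that, for some $\theta=\theta(n,\beta)\in(0,1/4)$ and small $\delta$, every harmonic function $h$ on such a ball $B(x,s)$ satisfies
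\begin{equation}\label{decay}
\inf_{a\text{ affine}}\ \sup_{B(x,\theta s)}|h-a\circ u|\le\theta^{2-\beta}\big[|h|\big]_{B(x,s)}.
\end{equation}
Take a sequence of counterexamples with $\delta,\beta'\to0$, rescaled so that $s=1$ and the mean on the right is $1$. By the mean value inequality and the Cheng--Yau estimate \cite{Li}, the functions are uniformly bounded and Lipschitz on $B(x,1/2)$. Along a subsequence they converge uniformly to a harmonic function on $B^n_{1/2}$ (see \cite[Section 4]{CJN}), while $T(u-u(x))$ converges to an isometry. The limit function is within $C(n)\theta^2$ of an affine one on $B^n_\theta$. This is a contradiction if $C(n)\theta^\beta<1$.

\smallskip\noindent{\bf 3.} We conclude by a Campanato iteration. On $B=B(x,s)$ let $\varphi_0\in H^1_0(B)$ solve $\Delta\varphi_0=\Delta\varphi$. By \eqref{LY}, Brownian motion started in $B$ lies outside $B$ at time $s^2$ with probability at least $1/C$. So the mean exit time is at most $Cs^2$, and $[|\varphi_0|]_B\le Cs^2[|\Delta\varphi|]_B$. Set $X(s)=\inf_a[|\varphi-a\circ u|]_{B(x,s)}$. Applying \eqref{decay} to $\varphi-\varphi_0-a\circ u$, we find
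\[
X(\theta s)\le\theta^{2-\beta}X(s)+Cs^2\big[|\Delta\varphi|\big]_{B(x,s)}.
\]
Iteration from $s=1$ and volume doubling give (ii).
\end{proof}

From now on $\delta$ is fixed, and a triple $(M,o,u)$ as in Lemma \ref{chart} is called a \emph{chart}. By (i) and invariance of domain, whenever $\overline B(x,s)\subset B(o,100)$ the set $u(B(x,s))$ contains the ball of radius $0.9s^{1+\beta}$ about $u(x)$. Also
\begin{equation}\label{bilip}
d(x,y)\le\Lambda|u(x)-u(y)|+\e^{10}.
\end{equation}
Hence a cube $S\subset B^n_{40}$ of side $s\ge\e^9$ satisfies $s^n/C\le\vol u^{-1}(S)\les s^n$. This has two consequences when $s\ge\e^3$. First, an affine function $a$ is comparable to its maximum on a subcube of side $s/C$, so that
\begin{equation}\label{affine}
\sup_S|a|+s|Da|\les\big[|a\circ u|\big]_{u^{-1}(S)}.
\end{equation}
Second, let $\varphi\ge0$ have Lipschitz constant at most $\e^{-4}$ on $u^{-1}(S)$. Cutting $S$ into cubes of side about $\e^8$, we obtain
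\begin{equation}\label{means}
[\varphi]_{u^{-1}(S)}\les[\varphi\circ u^{-1}]_S+\e^4,\qquad[\varphi\circ u^{-1}]_S\les[\varphi]_{u^{-1}(S)}+\e^4,
\end{equation}
where means on $S$ refer to Lebesgue measure.

\subsection{The size of the singular region}\label{sub:sing}

Set $k=n-2$ when working in $\M_{[D,v]}$, and $k=n-1$ when working in $\M_{[D]}$. Let $r_0(x)$ be the largest $r\in(0,\delta]$ such that $d_{GH}(B(y,s),B^n_s)\le\delta s$ whenever $d(x,y)+s<r/\delta$. The function $r_0$ is $1$-Lipschitz, and $x$ is $\delta$-regular in $(M,d/r)$ for every $r\le r_0(x)$. In the noncollapsed case the next lemma is a form of the quantitative stratification of \cite{ChN}. We give a short proof that covers both cases.

\begin{lemma}\label{singular}
For $0<s\le1$, the set $\{r_0\le s\}$ is covered by $Cs^{-k-\sigma}$ balls of radius $s$.
\end{lemma}

\begin{proof}
We claim that there is $\theta_0>0$ such that, for every $M$ in the class and every ball $B(x,r)$ with $r\le1$, the set $\{r_0\le\theta_0r\}\cap B(x,r)$ is covered by balls of radii $\theta_ir$, where
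\[
\theta_0\le\theta_i\le1/2,\qquad\textstyle\sum_i\theta_i^{k+\sigma}\le1.
\]
Otherwise take counterexamples with $\theta_0=1/j$ and rescale them by $1/r$. Along a subsequence the manifolds converge to a pointed space $X$, and the sets converge to a compact set $Z\subset X$.

If the sequence collapses, which can happen only for $k=n-1$, then $X$ has Hausdorff dimension at most $n-1$ by \cite[Theorem 3.1]{CC}. If it does not, the singular set of $X$ has dimension at most $n-2$ by \cite[Section 6]{CC}. In this case $Z$ consists of singular points. Indeed, for large $j$, all the balls within a fixed small distance of a regular point are $\delta$-close to Euclidean ones \cite[Appendix 1]{CC}, so that $r_0/r$ stays bounded below there.

In both cases $Z$ is covered by finitely many open balls with radii $\theta_i\le1/2$ and $\sum\theta_i^{k+\sigma}\le1$. For large $j$ this covering transfers to the counterexamples, and the claim follows.

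Now cover $M$ by $C$ unit balls, and apply the claim repeatedly to every ball of radius at least $s/\theta_0$. We end with a covering of $\{r_0\le s\}$ by balls with radii $s_i\in[s,s/\theta_0]$ and $\sum s_i^{k+\sigma}\le C$. Each of them is covered by $C$ balls of radius $s$.
\end{proof}

\section{Lower entropy estimates}\label{sec:lower}

Let $\T^n=\T^2\times\T^m$, $m=n-2$, be the flat cubic torus of side $b=D/\sqrt n$, with coordinates $(z,y)$. It has diameter $D/2$ and volume larger than $v$. In this section $c,C$ are positive constants depending on $n,D$, the parameter $\rho>0$ is small, and
\[
\lambda\doteq|\ln\rho|,\qquad\mu\doteq\lambda^{-3}.
\]

\subsection{A tube of positive Ricci curvature}

We gain Ricci curvature by letting the flat factor shrink away from an axis, as in the examples of Nabonnand \cite{Na} and of Pan and Wei \cite{PW}. The warping is so weak that no collapse occurs.

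\begin{lemma}\label{tube}
There are smooth metrics $\gamma_0$ on $\T^n$, converging uniformly to the flat metric as $\rho\to0$, with $\Ric\ge-o(1)$. On $\{|z|\le\rho\}$ they satisfy $\Ric\ge c\mu\rho^{-2}$, and the derivatives of order $j\le2$ of $\gamma_0-|dz|^2-|dy|^2$ are $O(\mu\rho^{-j})$.
\end{lemma}

\begin{proof}
Fix a smooth function $\omega$ on $\T^2$, equal to $|z|^2$ for $|z|\le b/4$ and positive elsewhere. For a constant $A$ to be chosen, set
\[
L=\tfrac12\ln(1+\omega/\rho^2),\qquad a=-A\mu(L+L^2),\qquad h=(1-\mu L)^{1/m},\qquad\gamma_0=e^{2a}|dz|^2+h^2|dy|^2.
\]
Since $0\le L\le\lambda+C$, we have $a\to0$ and $h\to1$ uniformly. On $\{|z|\ge b/4\}$ the convergence holds in $C^2$, so the curvature tends to zero there.

On $\{|z|\le b/4\}$ put $q=\rho^2+|z|^2$. With Euclidean derivatives,
\[
\nabla L=z/q,\qquad|D^2L|\le1/q,\qquad\Delta L=2\rho^2/q^2,\qquad\Delta(L+L^2)\ge\Delta L+2|\nabla L|^2=2/q.
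\]
The Ricci tensor of the warped product is block diagonal, with blocks
\[
-\Delta a\,|dz|^2-\frac mh\Hess h\qquad\text{and}\qquad-\frac{e^{-2a}\Delta(h^m)}{mh^m}\,h^2|dy|^2,
\]
where the Hessian refers to $e^{2a}|dz|^2$. The second block is at least $c\mu\rho^2q^{-2}|dy|^2$. For small $\rho$ we have $|\nabla a|\le q^{-1/2}$, and therefore
\[
\frac mh|\Hess h|\le C\big(|D^2h|+|\nabla a||\nabla h|\big)\le C_0\mu/q
\]
with $C_0$ independent of $A$. Since $-\Delta a\ge2A\mu/q$, the choice $A=C_0$ makes the first block at least $C_0\mu q^{-1}|dz|^2$. On $\{|z|\le\rho\}$ one has $L\le1$ and $\rho^2\le q\le2\rho^2$, and the remaining assertions follow.
\end{proof}

\subsection{A family of perturbations}

The Gromov--Hausdorff distance allows arbitrary relabellings of the points. To overcome this freedom we prescribe many more independent distances than there are test points.

\begin{proposition}\label{family}
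Let $\nu=\lceil8n\lambda\rceil$. For small $\rho$ there are an integer $N\ge c\rho^{2-n}$, a set $Y\subset\T^n$ of $2\nu N$ points, and $2^{\nu^2N}$ metrics on $\T^n$ belonging to $\M_{[D,v]}$, whose distance functions pairwise differ by at least $c_1\rho\lambda^{-6}$ somewhere on $Y\times Y$. Here $c_1=c_1(n,D)>0$.
\end{proposition}

\begin{proof}
{\bf 1.} Choose $N\ge c\rho^{2-n}$ disjoint flat balls of radius $\rho$ centred on $\{z=0\}$. On each of them use coordinates $\xi$, obtained by translation and dilation, that range over $B^n_1$. Put in $Y$ the points
\[
p_i=\tfrac1{10}(-1,i/\nu,0,0,\dots,0),\qquad q_j=\tfrac1{10}(1,0,j/\nu,0,\dots,0),\qquad1\le i,j\le\nu.
\]
The midpoints $m_{ij}$ of the segments $[p_i,q_j]$ lie in $\{\xi_1=0\}$ and are $1/(20\nu)$-separated. Each segment meets this hyperplane at an angle whose sine exceeds $4/5$. It therefore stays at distance at least $1/(25\nu)$ from the other midpoints.

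Let $\phi_{ij}$ be a bump with values in $[0,1]$, supported in the ball of radius $1/(100\nu)$ about $m_{ij}$, equal to $1$ on the ball of half that radius, and with $C^2$ norm at most $C\nu^2$. There are $\nu^2N$ bumps in all, with disjoint supports. For each subset $\iota$ of them set
\[
\gamma_\iota=\Big(1+c_2\mu\nu^{-2}\sum_{\phi\in\iota}\phi\Big)^2\gamma_0.
\]
In the coordinates $\xi$ we have $\Ric(\gamma_0)\ge c\mu|d\xi|^2$, and the conformal factor changes the Ricci tensor by at most $Cc_2\mu$. For small $c_2>0$ and small $\rho$, all the $\gamma_\iota$ thus belong to $\M_{[D,v]}$.

\smallskip\noindent{\bf 2.} Let $\phi_{ij}\in\iota\setminus\iota'$, and take a minimizing $\gamma_\iota$-geodesic from $p_i$ to $q_j$. On $B^n_1$ the metric $\rho^{-2}\gamma_\iota$ is within a factor $1+C\mu$ of $|d\xi|^2$. So the geodesic stays in $B_1^n$ and has Euclidean length at most $(1+C\mu)|p_i-q_j|$. Hence it lies within $C\sqrt\mu=o(1/\nu)$ of $[p_i,q_j]$. It misses all the other bumps, and runs for a length at least $1/(200\nu)$ in $\{\phi_{ij}=1\}$. Its $\gamma_{\iota'}$-length is therefore smaller than its $\gamma_\iota$-length by at least $c\mu\nu^{-3}\rho\ge c_1\rho\lambda^{-6}$.
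\end{proof}

\subsection{Conclusion of the proof of the lower bounds}

We follow the usual counting scheme for families of bumps (see for instance \cite[Section 3.2]{AGN}): the size of the family is divided by the largest number of its members that fit in one set of a covering. Define $\rho$ by $c_1\rho\lambda^{-6}=20\e$, so that $\lambda/|\ln\e|\to1$. Consider a set of diameter at most $2\e$ that contains a member $M_0$ of the family in Proposition \ref{family}. Let $Z$ be an $\e$-net of $M_0$ with $\#Z\le C\e^{-n}\le2^{\nu/4}$.

For each member $\gamma_\iota$ in this set there is a map $Y\to Z$ that distorts the $\gamma_\iota$-distances by at most $7\e$. Two members with the same map have distance functions within $14\e$ of each other on $Y\times Y$, and so they coincide. The set thus contains at most $(\#Z)^{2\nu N}\le2^{\nu^2N/2}$ members. Consequently
\[
H_\e(\M_{[D,v]})\ge\nu^2N/2\ge c\rho^{2-n}\ge c\,\e^{2-n}|\ln\e|^{-6(n-2)}.
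\]
This proves Theorem \ref{main}-(i) and, by inclusion, the lower bound in Theorem \ref{general}.\qed

\section{Upper entropy estimates}\label{sec:upper}

We shall attach to every manifold a string of bits, its \emph{code}, so that manifolds with the same code are close. When two manifolds $M,M'$ are compared, primes denote objects on $M'$.

\subsection{Transfer of Lipschitz functions}

Given a length $\ell\in[\e,D]$, set
\[
t\doteq\e\ell,\qquad w\doteq\sqrt t,\qquad\eta\doteq\e/\ell.
\]
Notice that $\e\le w\le\ell$, $\ t\le D^2\eta$, $\ \eta\ge\e/D$ and $\eta w\le\e$. Write $\|\varphi\|=\sup|\varphi|+\Lip\varphi$.

\begin{definition}
A \emph{frame} at length $\ell$ on $M$ consists of finitely many disjoint Borel sets, called \emph{cells}, and of at most $\e^{-2n}$ functions $e_a$ with $\|e_a\|\le1$, such that:
\begin{itemize}
\item[-] each cell $Q$ has $\diam Q\le\Lambda^{-3}w$, and $V(x,w)\les\vol Q$ for $x\in Q$;
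\item[-] each cell and each point meet at most $\Lambda$ of the supports of the $e_a$, and each ball of radius $\Lambda w$ meets $\les1$ of them.
\end{itemize}
A \emph{combination} is a function $g=\sum c_ae_a$ with $|c_a|\le\e^{-2}$. If $M'$ has a frame with the same index set, the \emph{copy} of $g$ is $g'=\sum c_ae_a'$.
\end{definition}

Every combination satisfies $\|g\|\le\e^{-3}$. Let $E_{p,q}\doteq d_p+d_q-d(p,q)\ge0$ be the excess function. In each cell $Q$ we \emph{mark} $\lceil\Lambda\rceil$ points in such a way that
\begin{equation}\label{marked}
\min_{x\text{ marked}}E_{p,q}(x)\le2[E_{p,q}]_Q+12\e\qquad\text{for all $p,q$ within distance $D$ of $Q$.}
\end{equation}
Independent uniformly distributed points have this property with positive probability. Indeed, for fixed $p,q$, the minimum exceeds twice the mean with probability at most $2^{-\Lambda}$, and it suffices to consider the $C\e^{-2n}$ pairs from an $\e$-net.

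The \emph{record} of a cell $Q$ consists of the following data.
\begin{itemize}
\item[(R1)] The set $J_Q$ of indices $a$ such that the support of $e_a$ meets $Q$, and the means $[\langle\nabla e_a,\nabla e_b\rangle]_Q$, for $a,b\in J_Q$, rounded to multiples of $e^{-\Lambda}$.
\item[(R2)] A Euclidean norm $|\cdot|_Q$ on $\R\times\R^{J_Q\times J_Q}$ such that $|\xi|_Q\le N_Q(\xi)\le3\Lambda|\xi|_Q$, where
\[
N_Q(\xi)\doteq\Big[\Big|\xi_0+\sum\xi_{ab}\langle\nabla e_a,\nabla e_b\rangle\Big|\Big]_Q+e^{-\Lambda}|\xi|.
\]
\item[(R3)] For each marked point $x$, the indices $a$ such that the support of $e_a$ meets $B(x,\Lambda w)$, and the corresponding values $P_te_a(x)$, rounded to multiples of $e^{-\Lambda}$.
\end{itemize}
In (R2) the dimension is at most $\Lambda^2+1$, so John's theorem gives a Euclidean norm within a factor $\sqrt{\Lambda^2+1}$ of $N_Q$. Since $e^{-\Lambda}|\xi|\le N_Q(\xi)\le2\Lambda|\xi|$, its matrix can be taken with entries in $e^{-3\Lambda}\mathbb Z$ at the cost of a factor $2$. A record thus takes $\les1$ bits.

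Records do not control $|\nabla g'|$ pointwise. They do control the quantity
\[
\Theta(g,Q)\doteq[\psi]_Q+\frac1{3\Lambda}\big[|\psi|\big]_Q,\qquad\psi\doteq|\nabla g|^2-1,
\]
and this is enough once the heat flow is applied.

\begin{lemma}\label{transfer}
Let $g$ be a combination and $g'$ its copy.
\begin{enumerate}
\item[(i)] If $Q$ and $Q'$ have the same record, then $\Theta(g',Q')\le2[\psi_+]_Q$ up to a negligible error. At corresponding marked points, $P_tg(x)-P_tg'(x')$ is negligible.
\item[(ii)] If $B(z,\Lambda w)$ is covered by cells with $\Theta(g,Q)\les\eta$, then $|\nabla P_tg|(z)-1\les\eta$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Up to negligible errors, (R1) gives $[\psi']_{Q'}=[\psi]_Q$, and (R2), applied to $\xi=(-1,(c_ac_b))$, gives $[|\psi'|]_{Q'}\le3\Lambda[|\psi|]_Q$. Since $\psi+|\psi|=2\psi_+$, the first assertion follows. The second one follows from (R3) and \eqref{tail}.

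(ii) Let $Q$ be one of these cells, meeting the ball. By \eqref{LY}, on $Q$ the function $K_t(z,\cdot)$ equals its mean times $1+O(\Lambda^{-2})$. Hence
\[
\int_QK_t(z,\cdot)\,\psi\le\Big([\psi]_Q+C\Lambda^{-2}\big[|\psi|\big]_Q\Big)\int_QK_t(z,\cdot)\le\Theta(g,Q)\int_QK_t(z,\cdot).
\]
The rest of $M$ contributes a negligible amount, by \eqref{tail}. So $P_t\psi(z)\les\eta$, and we conclude by \eqref{BE}.
\end{proof}

The next lemma extends a comparison of distances from length $\ell$ to length $\Lambda\ell$. Its first step is the integral excess estimate of Colding and Naber \cite{CoN}.

\begin{lemma}\label{bridge}
Let $p,q\in M$ with $d(p,q)\le D$, and set $f=\min\{d_p,d(p,q)\}$. Let $p',q'\in M'$ with $\ell<d(p',q')\le\min\{\Lambda\ell,D\}$. Let $g'$ be a combination of a frame at length $\ell$ on $M'$, and let $0\le\kappa\le1$. Assume that $B(p',2d(p',q')+\Lambda w)$ is covered by cells $Q'$ with the following properties.
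\begin{enumerate}
\item[(a)] $\Theta(g',Q')\les\eta$.
\item[(b)] For all $z_1,z_2\in M'$ within distance $D$ of $Q'$, there are $x'\in Q'$ and $x\in M$ with
\[
E_{z_1,z_2}(x')+|P_{2t}f(x)-P_tg'(x')|\les\e+[E_{z_1,z_2}]_{Q'}.
\]
\item[(c)] These pairs satisfy $d(p,x)\le d(p',x')+\kappa$ if $d(p',x')\le\ell$, and $d(q,x)\le d(q',x')+\kappa$ if $d(q',x')\le\ell$.
\end{enumerate}
Then $d(p,q)-d(p',q')-2\kappa\les\e$.
\end{lemma}

\begin{proof}
{\bf 1.} Let $z$ lie on a minimizing geodesic from $z_1$ to $z_2$, of length at most $D$, at distance at least $\ell/4$ from both ends. By \eqref{lap}, $P_tE_{z_1,z_2}(z)\le Ct/\ell=C\e$. The excess is nonnegative, so the lower bound in \eqref{LY} gives $[E_{z_1,z_2}]_{Q'}\les\e$ for the cell $Q'$ containing $z$.

\smallskip\noindent{\bf 2.} Apply this to a minimizing geodesic from $p'$ to $q'$, with $z$ at distance $\ell/3$ from $p'$, and let $(x,x')$ be given by (b). Then $3\ell/5\le d(x',q')\le d(p',q')$. Apply it again to a minimizing geodesic from $x'$ to $q'$, with $z$ at distance $\ell/3$ from $q'$, and let $(y,y')$ be given by (b). Both $d(p',x')$ and $d(q',y')$ lie in $[\ell/4,\ell/2]$, and
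\begin{equation}\label{three}
d(p',x')+d(x',y')+d(y',q')-d(p',q')=E_{p',q'}(x')+E_{x',q'}(y')\les\e.
\end{equation}

\noindent{\bf 3.} Since $d(p,q)-d_q\le f\le d_p$, we have
\[
d(p,q)\le P_{2t}d_p(x)+\big(P_{2t}f(y)-P_{2t}f(x)\big)+P_{2t}d_q(y).
\]
By \eqref{lap} and (c), the first term is at most
\[
\big((d(p',x')+\kappa)^2+Ct\big)^{1/2}\le d(p',x')+\kappa+C\e.
\]
Likewise the last one is at most $d(q',y')+\kappa+C\e$. By (b), the middle term differs by $\les\e$ from $P_tg'(y')-P_tg'(x')$. A minimizing geodesic from $x'$ to $y'$ stays in $B(p',2d(p',q'))$, so (a) and Lemma \ref{transfer}-(ii) give
\[
P_tg'(y')-P_tg'(x')-d(x',y')\les\eta\Lambda\ell\les\e.
\]
Adding up and using \eqref{three}, we obtain the result.
\end{proof}

\subsection{Upper estimates for a single chart}

Let $(M,o,u)$ be a chart, and let $G=(\langle\nabla u^i,\nabla u^j\rangle)_{ij}$. Then $0\le G\le1.21\,I$, and since $u$ is harmonic,
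\begin{equation}\label{chain}
\Delta(F\circ u)=G:(D^2F)\circ u.
\end{equation}
In this subsection $\Lambda^{c_0}\e\le\ell\le2$, where $c_0=c_0(n)$ will be fixed in Lemma \ref{tree}.

Take the half-open dyadic cubes with side in $(\Lambda^{-10}/2,\Lambda^{-10}]$ that meet $B^n_{12}$. Subdivide them dyadically down to the side $s_0\in(\Lambda^{-5}w/2,\Lambda^{-5}w]$, and call the cubes of side $s_0$ \emph{small}. We write $y_S$ for the centre of a cube $S$, $\,rS$ for its concentric dilate by a factor $r$, and $S^*=\Lambda^8S$. For a small cube, $\diam u^{-1}(3S)\le\Lambda^{-3}w$, and $u^{-1}(\frac12S^*)$ contains the $\Lambda^2w$-neighbourhood of $u^{-1}(3S)$.

The following coding is an adaptive approximation in the manner of Birman and Solomyak \cite{BS}.

\begin{lemma}\label{tree}
With $\les\e^{2-n}$ bits one can specify $\les\e^{2-n}$ small cubes, called \emph{bad}, and for every other small cube $S$, called \emph{good}, an affine map $A_S$ with values in the symmetric matrices, such that
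\begin{equation}\label{good}
\big[|G-A_S\circ u|\big]_{u^{-1}(S^*)}\les\eta,\qquad|DA_S|\les\frac{\sqrt\eta}w,\qquad\Lambda^{-1}I\le A_S(y_S)\le2I.
\end{equation}
\end{lemma}

\begin{proof}
{\bf 1.} For a unit vector $\xi$, Bochner's formula gives $\Delta|\nabla(\xi\cdot u)|^2\ge-C$. By \cite[Theorem 6.33]{CC0} there is a nonnegative cutoff with bounded Laplacian, equal to $1$ on $B(o,30)$ and supported in $B(o,60)$. Integrating against it and polarizing, we get $\int_{B(o,30)}|\Delta G|\le C$. On $B(o,20)$ set
\[
\mathfrak m(x)=1+\sup_{r\le1}\big[|\Delta G|\big]_{B(x,r)}.
\]
The maximal inequality gives $\vol\{\mathfrak m>\tau\}\le C/\tau$ for all $\tau>0$. Call a cube $S$ of side $s$ \emph{flat} if $u^{-1}(S)$ contains a point $x$ with $s^2\mathfrak m(x)\le\eta$. At most $Cs^{2-n}/\eta$ cubes of side $s$ are not flat.

\smallskip\noindent{\bf 2.} Let $S$ be flat, with $x$ as above. For $s\le r\le1$, Lemma \ref{chart}-(ii) provides an affine map $A^r$, with symmetric values, such that $[|G-A^r\circ u|]_{B(x,r)}\les r^2\eta/s^2$. The ball $B(x,r)$ contains the preimage of a cube of side $r/(C\Lambda)$. So \eqref{affine} gives
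\[
|DA^r-DA^{r'}|\les r\eta/s^2\quad\text{for }r\le r'\le\min\{2r,1\},\qquad|DA^{r_*}|\les1/r_*\quad\text{for }r_*=s/\sqrt\eta\le1.
\]
Set $\hat A_S=A^{r_1}$ with $r_1=\Lambda^{10}s$, and note that $u^{-1}(S^*)\subset B(x,r_1)$. Summing a geometric series between $r_1$ and $r_*$, we find
\begin{equation}\label{flat}
\big[|G-\hat A_S\circ u|\big]_{u^{-1}(S^*)}\les\eta,\qquad|D\hat A_S|\les\sqrt\eta/s.
\end{equation}
If $S$ and its parent $S_1$ are both flat, then $S^*\subset S_1^*$, and \eqref{affine} gives $|\hat A_S-\hat A_{S_1}|\les\eta$ on $S^*$.

\smallskip\noindent{\bf 3.} Let $\mathcal T$ be the family formed by the cubes that are not flat and by their ancestors. Since $n\ge4$ and $w\ge\e$,
\[
\#\mathcal T\les w^{2-n}/\eta=w^{4-n}\e^{-2}\le\e^{2-n}.
\]
The maximal cubes not in $\mathcal T$ are initial cubes or children of cubes in $\mathcal T$, so they obey the same bound. We store $\mathcal T$ and, for each such maximal cube $\hat S$, the coefficients of $\hat A_{\hat S}$ rounded to multiples of $\e^3$. This takes $C|\ln\e|$ bits per cube.

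The bad cubes are the small cubes in $\mathcal T$. A good cube $S$ lies in a unique $\hat S$, and we let $A_S$ be the map stored for $\hat S$. The at most $C|\ln\e|$ cubes between $S$ and $\hat S$ are all flat. Therefore $|A_S-\hat A_S|\les\eta$ on $S^*$, and the first two bounds in \eqref{good} follow from \eqref{flat} for $S$ and for $\hat S$.

\smallskip\noindent{\bf 4.} Let $x=u^{-1}(y_S)$ and $|\xi|=1$. The image of $B(x,w/2)$ contains the ball of radius $0.9(w/2)^{1+\beta}$ about $y_S$. Hence $|\nabla(\xi\cdot u)|\ge w^\beta/2$ somewhere in $B(x,w/2)$. The mean value inequality for the subsolution $|\nabla(\xi\cdot u)|^2$ then gives $[G]_{B(x,w)}\ge C^{-1}w^{2\beta}I\ge2\Lambda^{-1}I$. By the bounds just proved,
\[
\big|A_S(y_S)-[G]_{B(x,w)}\big|\les\sqrt\eta\le\Lambda^{-c_0/2},
\]
with an implicit exponent independent of $c_0$. For $c_0$ large the difference is at most $\Lambda^{-1}$, which yields the last bound in \eqref{good}.
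\end{proof}

On a good cube, the stored map determines the heat flow.

\begin{lemma}\label{duhamel}
For each good cube $S$ there is a linear operator $T_S$ on Lipschitz functions on $\R^n$, depending only on $S,t,A_S$, with the following properties. If $\Lip F\les1$, then on $3S$
\begin{equation}\label{smooth}
|T_SF-F(y_S)|\les w,\qquad|D^jT_SF|\les C_j\big(\sqrt\Lambda/w\big)^{j-1}\quad(j\ge1),
\end{equation}
with an implicit exponent independent of $j$. If moreover $|\varphi|\le\e^{-3}$ on $M$ and $|\varphi-F\circ u|\le\e^{10}$ on $u^{-1}(S^*)$, then $Z=P_t\varphi-(T_SF)\circ u$ satisfies
\begin{equation}\label{remainder}
\big[|Z|+w|\nabla Z|\big]_{u^{-1}(3S)}\les\eta w.
\end{equation}
\end{lemma}

\begin{proof}
{\bf 1.} Write $A_S:D^2=L_0+L_1$, where $L_0=A_S(y_S):D^2$. By \eqref{good}, the coefficients of $L_1$ are $\les\sqrt\eta$ on $S^*$. The commutator $L_2=L_0L_1-L_1L_0$ is homogeneous of order three, with constant coefficients $\les\sqrt\eta/w$. For $0<s\le t$ set
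\[
F_s=e^{sL_0}F,\qquad W_s=sL_1F_s+\tfrac12s^2L_2F_s,\qquad U_s=F_s+W_s,\qquad T_SF=U_t.
\]
A direct computation gives $(\partial_s-L_0)W_s=L_1F_s$, and hence $(\partial_s-L_0-L_1)U_s=-L_1W_s$. The function $F_s$ is the convolution of $F$ with a Gaussian whose covariance lies between $2s\Lambda^{-1}I$ and $4sI$. Thus, on $S^*$,
\[
|F_s-F|+|W_s|\les\sqrt s,\qquad|D^jF_s|+\eta^{-1/2}|D^jW_s|\les C_j(\Lambda/s)^{(j-1)/2}\quad(j\ge1).
\]
This proves \eqref{smooth}. Together with \eqref{chain}, it also gives
\begin{equation}\label{source}
\big|(\partial_s-\Delta)(U_s\circ u)\big|\les s^{-1/2}\big(|G-A_S\circ u|+\eta\big)\qquad\text{on }u^{-1}(S^*).
\end{equation}

\noindent{\bf 2.} Let $\zeta$ be a standard cutoff, equal to $1$ on $\frac12S^*$ and supported in the interior of $S^*$. Apply Duhamel's formula on $M$ to $(\zeta U_s)\circ u$. The source terms that contain derivatives of $\zeta$ involve only $U_s$ and $DU_s$. They are bounded by a fixed power of $1/\e$, and are supported at distance at least $\Lambda^2w$ from $u^{-1}(3S)$. By \eqref{tail}, their contribution to $Z$ and $\nabla Z$ is negligible. In the same way, the initial discrepancy $\varphi-(\zeta F)\circ u$ contributes at most $C\e^{10}$ to $|Z|+w|\nabla Z|$.

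By \eqref{good} and \eqref{source}, the remaining source has $L^1$ norm $\les\eta w^ns^{-1/2}$. By \eqref{tail}, its contribution to the integral of $|Z|+w|\nabla Z|$ is
\[
\les\eta w^n\int_0^ts^{-1/2}\big(1+w(t-s)^{-1/2}\big)\,ds\les\eta w^{n+1}.
\]
Since $w^n\les\vol u^{-1}(3S)$, we obtain \eqref{remainder}.
\end{proof}

Given two charts, we say that $x\in B(o,50)$ and $x'\in B(o',50)$ are \emph{matched} if $|u(x)-u'(x')|\le\e$.

\begin{proposition}\label{local}
Charts can be given codes of $\les\e^{2-n}$ bits in such a way that, for two charts with the same code,
\[
|d(p,q)-d(p',q')|\les\e
\]
whenever $p,q\in B(o,1)$ are matched with $p',q'\in B(o',1)$.
\end{proposition}

\begin{proof}
{\bf 1.} For each of the lengths $\ell=\ell_j\doteq\Lambda^{c_0+j}\e<2$, $j\ge0$, we store the data of Lemma \ref{tree} and build a frame. Its cells are the sets $u^{-1}(S)$, where $S$ is a small cube meeting $B^n_{11}$. They cover $B(o,10)$. Let $\{\chi_S\}$ be a fixed smooth partition of unity associated with the lattice of small cubes, with $\chi_S$ supported in the interior of $3S$ and $|D^i\chi_S|\le Cs_0^{-i}$ for $i\le2$. The functions of the frame are the following.
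\begin{itemize}
\item[-] For good $S$, the functions $C^{-1}s_0\,\chi_S(u)\big((u-y_S)/s_0\big)^\alpha$, where $\alpha$ is a multi-index with $|\alpha|\le\lceil1/\sigma\rceil$ and $C$ is a fixed large constant.
\item[-] For bad $S$, an Auerbach basis, for the norm $\|\cdot\|$, of the space $\chi_S(u)\mathcal F_x$, with $x=u^{-1}(y_S)$ and $\mathcal F_x$ as in Lemma \ref{spaces}. We store its dimension.
\end{itemize}
Recall that an Auerbach basis consists of unit vectors, and that the coordinates of a vector in such a basis are bounded by its norm.

We store the record of the cell $u^{-1}(S)$ only if $S^*$ meets $3\tilde S$ for some bad cube $\tilde S$. For the marked points $x$ of these cells we also store $u(x)$, to within $\e/2$. There are $\les\e^{2-n}$ such cells and at most $2/\sigma$ lengths, so the code has the required size.

\smallskip\noindent{\bf 2.} Fix one of these lengths, and a $1$-Lipschitz function $f$ on $M$ with $|f|\le D$. By \eqref{bilip}, the $\Lambda$-Lipschitz function
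\[
F(y)=\inf_{x\in B(o,50)}\big(f(x)+\Lambda|y-u(x)|\big)
\]
satisfies $|f-F\circ u|\le\e^{10}$ on $B(o,50)$. For good $S$, let $\pi_S$ be the Taylor polynomial of $T_SF$ at $y_S$, of degree $\lceil1/\sigma\rceil$, and put $h_S=\pi_S\circ u$. Since $\sqrt\Lambda\,s_0/w\le\Lambda^{-4}$, \eqref{smooth} shows that $T_SF-\pi_S$ has $C^1$ norm $\les\e^4$ on $3S$. For bad $S$, let $h_S$ be the approximation of $P_tf$ given by Lemma \ref{spaces}. Then
\[
g=\sum_S\chi_S(u)\,h_S
\]
is a combination, because its coefficients are $\les1/s_0$.

On $u^{-1}(3S)$, the quantity $|h_S-P_tf|+w|\nabla(h_S-P_tf)|$ is $\les w$ pointwise and $\les\eta w$ in the mean. For good $S$ this follows from \eqref{smooth}, \eqref{remainder} and $|P_tf-f|\le Cw$; for bad $S$ the quantity is negligible. The same two bounds then hold for $g-P_tf$ on the preimage of every small cube meeting $B^n_{11.5}$. By \eqref{BE}, $|\nabla P_tf|^2\le1+C\eta$. Using also \eqref{LY} and \eqref{tail}, we conclude that on every cell $Q$
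\begin{equation}\label{approx}
[\psi_+]_Q\les\eta,\qquad\sup_Q|P_tg-P_{2t}f|\les\e.
\end{equation}

\noindent{\bf 3.} Let $(M',o',u')$ have the same code, and let $g'$ be the copy of $g$. We show that every cell $Q'=u'^{-1}(S)$ satisfies (a) and (b) of Lemma \ref{bridge}, with $x,x'$ matched. For a cell whose record is stored, this follows from Lemma \ref{transfer}-(i), \eqref{marked} and \eqref{approx}.

For any other cell, only good cubes contribute to $g$ and $g'$ over $S^*$. There we have $g=\Gamma\circ u$ and $g'=\Gamma\circ u'$ with the same function $\Gamma=\sum\chi_{\tilde S}\pi_{\tilde S}$. By \eqref{smooth}, overlapping polynomials differ by $\les w$, and so $|D\Gamma|\les1$ and $|D^2\Gamma|\les1/w$ on $S^*$. Put $\hat\psi=A_S(D\Gamma,D\Gamma)-1$ and $Q=u^{-1}(S)$. By \eqref{good}, both $[|\psi-\hat\psi\circ u|]_Q$ and $[|\psi'-\hat\psi\circ u'|]_{Q'}$ are $\les\eta$. Applying \eqref{means} in both charts, we find
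\[
\Theta(g',Q')\le2[\psi'_+]_{Q'}\les\eta+[\hat\psi_+]_S\les\eta+[\psi_+]_Q\les\eta,
\]
which is (a).

Next, extend $\Gamma$ from $S^*$ to $\R^n$ with the same Lipschitz constant, and apply Lemma \ref{duhamel} in both charts. The remainders $Z=P_tg-(T_S\Gamma)\circ u$ and $Z'=P_tg'-(T_S\Gamma)\circ u'$ involve the same function $T_S\Gamma$. By \eqref{remainder} and \eqref{means}, the Lebesgue mean on $S$ of
\[
|Z|\circ u^{-1}+|Z'|\circ u'^{-1}+E_{z_1,z_2}\circ u'^{-1}
\]
is $\les\e+[E_{z_1,z_2}]_{Q'}$. Take $y\in S$ where this sum does not exceed its mean. In view of \eqref{approx}, the points $x=u^{-1}(y)$ and $x'=u'^{-1}(y)$ satisfy (b).

\smallskip\noindent{\bf 4.} Let $R_j=4-\sum_{i<j}\ell_i$. We prove by induction that there is $\kappa_j\les\e$ such that $d(p,q)\le d(p',q')+\kappa_j$ for all matched pairs with
\[
p',q'\in B(o',R_j),\qquad d(p',q')\le\min\{\ell_j,2\}.
\]
For $j=0$ this follows from \eqref{bilip}. Suppose it holds for $j$, with $\ell_j<2$, and let $p',q'\in B(o',R_{j+1})$ satisfy $\ell_j<d(p',q')\le\min\{\ell_{j+1},2\}$. Apply Steps 2 and 3 at length $\ell_j$ to $f=\min\{d_p,d(p,q)\}$. The ball in Lemma \ref{bridge} lies in $B(o',10)$, and (c) holds with $\kappa=\kappa_j$ by the inductive assumption. Hence we may take $\kappa_{j+1}=2\kappa_j+C\Lambda^c\e$, with $c$ independent of $j$.

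After at most $2/\sigma$ steps we reach $\ell_j\ge2$, with $R_j\ge1$. The doublings cost only a constant factor. Exchanging the two charts completes the proof.
\end{proof}

\subsection{Conclusion of the proofs of Theorem \ref{main}-(ii) and Theorem \ref{general}}\label{sub:end}

Let $M$ belong to $\M_{[D,v]}$ or to $\M_{[D]}$, and let $k$ be as in Subsection \ref{sub:sing}, so that $k\ge n-2\ge n/2$.

\medskip\noindent{\bf 1.} The function $r(x)=\max\{\e,r_0(x)/1000\}$ is $10^{-3}$-Lipschitz. Choose a maximal family of disjoint balls $B(x_i,r(x_i)/3)$, and set $r_i=\e\lceil r(x_i)/\e\rceil\le2r(x_i)$. The balls $B(x_i,r_i)$ cover $M$. Call $i,j$ \emph{neighbours} if $d(x_i,x_j)\le10(r_i+r_j)$. Neighbours satisfy $r_j\le3r_i$, and each index has at most $C$ of them. By Lemma \ref{singular} and volume comparison,
\begin{equation}\label{whitney}
\#\{i\ |\ s\le r_i\le2s\}\les s^{-k}\qquad(\e\le s\le1).
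\end{equation}
We store the radii $r_i$ and the lists of neighbours.

Call $i$ \emph{thick} if $r_i>\e$. In this case $500r_i\le r_0(x_i)$, so the manifold $(M,d/(500r_i))$ has a chart at $x_i$. We store its code from Proposition \ref{local}, with $\e/(500r_i)$ in place of $\e$. This takes $\les(r_i/\e)^{n-2}$ bits. If $\e/(500r_i)$ is not small, the proposition holds trivially with an empty code. Multiplying the chart by $500r_i$, we obtain a harmonic $1.1$-Lipschitz map $u_i$ on $B(x_i,5\cdot10^4r_i)$ that satisfies \eqref{bilip}.

\smallskip\noindent{\bf 2.} For thick neighbours $i,j$ we also store the transition map. Let $s=\sqrt{\e r_j}$ and $x\in B(x_j,3r_j)$. Apply Lemma \ref{chart}-(ii), in the chart at $x_j$, to the harmonic map $u_i$. With the mean value inequality, it gives an affine map $a$ such that $|u_i-a\circ u_j|\les s^2/r_j=\e$ on $B(x,s/2)$. Thus $u_i\circ u_j^{-1}$ is affine, up to $\les\e$, on each lattice cube of side $\Lambda^{-2}s$ meeting $B^n_{2.2r_j}$. We store these affine maps to within $\e$, using $\les(r_j/\e)^{n/2}$ bits. For two manifolds with the same code,
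\begin{equation}\label{transition}
|u_i\circ u_j^{-1}-u_i'\circ u_j'^{-1}|\les\e\qquad\text{on }B^n_{2.2r_j}.
\end{equation}
By \eqref{whitney}, the data stored so far take $\les\sum_i(r_i/\e)^{n-2}\les\e^{-k}$ bits.

\smallskip\noindent{\bf 3.} For each length $\ell=\Lambda^m\e\le D$, $m\ge0$, we build a frame around $U=\{r\le\Lambda\ell\}$. Take a maximal $\varrho$-separated set $\{z_\alpha\}$ in $M$, with $\varrho=\Lambda^{-3}w/4$. Take also a partition of unity $\{\chi_\alpha\}$, with $\chi_\alpha$ supported in $B(z_\alpha,2\varrho)$ and $\Lip\chi_\alpha\le C/\varrho$. The cells are the members of the Voronoi partition of $\{z_\alpha\}$ that meet $U$. The functions are Auerbach bases of the spaces $\chi_\alpha\mathcal F_{z_\alpha}$, for $z_\alpha$ within distance $3\Lambda w$ of $U$.

By Lemma \ref{singular}, $U$ is covered by $\les\ell^{-k}$ balls of radius $1000\Lambda\ell$. So the number of cells is
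\[
\les\ell^{-k}(\ell/w)^n=\e^{-k}(\e/\ell)^{k-n/2}\le\e^{-k}.
\]
We store the number of functions and the records of all the cells. For each marked point $x$ we store an index $i$ with $x\in B(x_i,r_i)$ and, if $i$ is thick, the value $u_i(x)$ to within $\e/2$. This completes the code of $M$, which has $\les\e^{-k}$ bits.

\smallskip\noindent{\bf 4.} Let $M,M'$ have the same code. We say that $x\in B(x_i,2r_i)$ and $x'\in B(x_i',2r_i)$ are \emph{linked through $i$} if either $i$ is not thick, or $|u_i(x)-u_i'(x')|\le\e$. Corresponding marked points are linked. Every point of either manifold is linked to some point of the other. Indeed, for $x\in B(x_i,r_i)$ one takes $x'=x_i'$ if $i$ is not thick. Otherwise one takes $x'=u_i'^{-1}(u_i(x))$, which lies in $B(x_i',2r_i)$ by Lemma \ref{chart}-(i). It remains to prove that
\begin{equation}\label{goal}
d(p,q)-d(p',q')\les\e
\end{equation}
whenever $p,p'$ are linked through some $i$, and $q,q'$ through some $j$.

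Suppose first that $i,j$ are neighbours. If one of them is not thick, both distances are at most $C\e$. If both are thick, \eqref{bilip} and \eqref{transition} give $|u_i(q)-u_i'(q')|\les\e$. Then, by \eqref{bilip} again, $p'$ and $q'$ are at distance $\les\e$ from $u_i'^{-1}(u_i(p))$ and $u_i'^{-1}(u_i(q))$. These two points lie in $B(x_i',500r_i)$, because $p,q\in B(x_i,46r_i)$. So \eqref{goal} follows from Proposition \ref{local}.

\smallskip\noindent{\bf 5.} We now prove \eqref{goal} for $d(p',q')\le\Lambda^m\e$, by induction on $m$. For $m=0$ the indices are neighbours. Assume that the inequality holds, with error $\kappa$, up to the length $\ell=\Lambda^m\e$, and let $\ell<d(p',q')\le\Lambda\ell$. By Step 4 we may suppose that $i,j$ are not neighbours. Then $r(x_i')\le r_i\le\Lambda\ell/8$. As $r$ is $10^{-3}$-Lipschitz, the ball $B(p',3\Lambda\ell)$ lies in $U'$, and is covered by the cells of the frame at length $\ell$.

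Let $f=\min\{d_p,d(p,q)\}$, and let $h_\alpha\in\mathcal F_{z_\alpha}$ approximate $P_tf$ as in Lemma \ref{spaces}. The sum $g=\sum\chi_\alpha h_\alpha$, over the indices used in the frame, is a combination. On the $2\Lambda w$-neighbourhood of $U$, the function $g-P_tf$ and its gradient are negligible. Thus \eqref{approx} holds on every cell. By Lemma \ref{transfer}-(i) and \eqref{marked}, the copy $g'$ satisfies (a) and (b) of Lemma \ref{bridge}, where $x,x'$ are corresponding marked points. These are linked, so (c) is the inductive assumption. We obtain \eqref{goal} with error $2\kappa+C\Lambda^c\e$. There are at most $2/\sigma$ steps, and \eqref{goal} is proved.

\smallskip
By symmetry, the linked pairs form a correspondence with distortion $\les\e$, and so $d_{GH}(M,M')\les\e$. The class is thus divided into at most $2^{C\e^{-k-c\sigma}}$ sets of diameter at most $C\e^{1-c\sigma}$, where $c$ depends only on $n$. Since $\sigma$ is arbitrarily small, its $\e$-entropy is $O(\e^{-k-\alpha})$ for every $\alpha>0$. For $k=n-2$ this is Theorem \ref{main}-(ii), and for $k=n-1$ it is the upper bound in Theorem \ref{general}.\qed

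\end{document}
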